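\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ben}{\mathbb N}
\newcommand{\bez}{\mathbb Z}
\newcommand{\beq}{\mathbb Q}
\newcommand{\ber}{\mathbb R}
\newcommand{\bec}{\mathbb C}
\newcommand{\bet}{\mathbb T}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arc}{arc}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Infinite monochromatic sums and products\\ in the rationals and the reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{{\it Keywords:} finite sums, finite products, partition regular,
Hindman's Theorem\hfill\break 2020 MSC: 05D10}}

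\begin{abstract}
Suppose that the rationals, or the reals, are finitely coloured. Must there be an
infinite set all of whose finite sums and finite products have the same colour?
Bergelson, Hindman and Leader showed that the answer is yes for measurable
colourings of the reals. Hindman, Ivan and Leader found a colouring of the
rationals which excludes every infinite set whose denominators involve only
finitely many primes. The general question has remained open in both fields.

We show that the answer is no in both. Indeed, there is a finite colouring of the
complex numbers for which no infinite set has its finite sums and its pairwise
products all of one colour. For the rationals, sums of at most two terms are
enough.
\end{abstract}

\section{Introduction}

A {\it finite colouring\/} of a set is a function from it to a finite set, and a
subset is {\it monochromatic\/} if the function is constant on it. We shall be
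concerned with the following subsets of a field.

\begin{definition}
Let $X=\langle x_n\rangle_{n=1}^\infty$ be a sequence in a field. Then
\begin{align*}
\FS(X)&=\textstyle\big\{\sum_{n\in F}x_n:F\subseteq\ben\hbox{ is finite and nonempty}\big\},\\
\FP(X)&=\textstyle\big\{\prod_{n\in F}x_n:F\subseteq\ben\hbox{ is finite and nonempty}\big\},\\
\SP(X)&=\{x_n+x_m:n<m\}\cup\{x_nx_m:n<m\}.
\end{align*}
We also write $X$ for the set of terms of the sequence.
\end{definition}

Hindman's Theorem \cite{H74} says that every finite colouring of the set $\ben$
of positive integers admits an injective sequence $X$ with $\FS(X)$
monochromatic. The same follows for $\FP(X)$ by considering powers of $2$. The
two conclusions cannot be combined: Hindman \cite{H84} found a finite colouring
of $\ben$ for which not even $\SP(X)$ can be monochromatic. Shorter proofs are
given in \cite{HIL} and \cite{DLMMR}.

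In $\beq$ or $\ber$ a sequence may tend to $0$, and this makes a considerable
difference, as was discovered in 1999.

\begin{theorem}[Bergelson, Hindman and Leader \cite{BHL}]\label{thmbhl}
Let $(0,1)$ be finitely coloured. If all colour classes are Lebesgue measurable,
or all have the property of Baire, then one of them contains $\FS(X)\cup\FP(X)$
for some injective sequence $X$.
\end{theorem}

Does such a sequence exist for every finite colouring of $\ber$, or of $\beq$? It
was shown in \cite{BHL} that it need not exist in the dyadic rationals. The
strongest negative result until now has been the following.

\begin{theorem}[Hindman, Ivan and Leader \cite{HIL}]
There is a finite colouring of $\beq$ such that, if $X$ is an injective sequence
and only finitely many primes divide the denominators of its terms, then
$\FS(X)\cup\FP(X)$ is not monochromatic.
\end{theorem}

Both questions are recorded as open in \cite{HIL}, and the one for $\beq$ again
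in \cite{DLMRV}. For finite sequences, by contrast, the results are positive.
After work of Moreira \cite{M} and of Bowen and Sabok \cite{BS}, Alweiss \cite{A}
proved that every finite colouring of $\beq$ admits arbitrarily long finite
sequences with all sums and products of one colour. A proof of the same statement
for $\ben$ is given in the recent preprint \cite{O}.

We answer both questions in the negative.

\begin{theorem}\label{main}
There is a finite colouring of $\bec$ for which no injective sequence $X$ has
$\FS(X)\cup\SP(X)$ monochromatic.
\end{theorem}

Our proof shares features with the method by which Davenport, Hindman, Leader and Strauss
\cite{DHLS}, building on \cite{HL}, characterised multiply kernel partition
regular matrices. They colour a number by its start position and leading digits
in base $p$, obtain approximate relations among the leading digits, and make
these exact by letting $p$ tend to infinity inside a closed set. That argument
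uses a different colouring for each $p$, whereas we are allowed only one. We
let each number choose its own base, and take the limit along the sequence $X$.

Theorem \ref{main} is proved in Section 2. In Section 3 we draw some
consequences, and show that in $\beq$ one can already prevent $X\cup\SP(X)$ from
being monochromatic.

We need two colourings of the circle $\bet=\ber/\bez$. For $t$ in $\ber$ or
$\bet$, let $\|t\|$ be the distance from $t$ to $\bez$. Let
$\arc(t)\in\{0,1,\ldots,7\}$ be the $j$ for which
$t\in[\frac j8,\frac{j+1}8)+\bez$, so that $\arc(t)=\arc(t')$ implies
$\|t-t'\|<\frac18$. The second is a start position colouring of a familiar kind,
arranged so that it survives passage to a limit.

\begin{lemma}\label{kappa}
There is a finite colouring $\kappa$ of $\bet$, having $\{0\}$ as a colour class,
such that if $t$ and $2t$ lie in the closure of the same colour class, then
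$t=0$.
\end{lemma}

\begin{proof}
Give $0$ its own colour. Divide $\{t:\|t\|\geq\frac18\}$ into finitely many arcs
of length at most $\frac1{16}$, each with its own colour. If $0<\|t\|<\frac18$,
colour $t$ by $\lfloor2\log_2\|t\|\rfloor$ modulo $4$, using four new colours.

If $t$ and $2t$ were in the closure of one of the arcs, we would have
$\frac18\leq\|t\|=\|2t-t\|\leq\frac1{16}$. If $t\neq0$ and $2t$ were in the
closure of one of the last four classes, we would have $\|2t\|=2\|t\|$. Then
$2\log_2\|t\|$ and $2\log_2\|t\|+2$ would both lie in $[j,j+1]+4\bez$ for some
$j$, which is impossible.
\end{proof}

\section{Excluding monochromatic sums and products}

Our colouring will be the common refinement of finitely many colourings. To
colour $z$ by a list of quantities means to colour it by the tuple of their
values. A quantity which is undefined at $z$ is given one extra value there.
Since $\FS(X)$ and $\SP(X)$ can only shrink when $X$ is replaced by a
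subsequence, we pass to subsequences freely.

Let $\bec^*=\bec\setminus\{0\}$, and define a continuous homomorphism
$L:\bec^*\to\bet$ by $L(z)=\log_2|z|+\bez$.

\begin{definition}
Let $X$ be an injective sequence in $\bec^*$ such that $L(x_n)\to0$ and no
$\|L(x_n)\|$ belongs to $\{0\}\cup\{2^{-j}:j\in\ben\}$. Then $X$ is {\it large\/}
if $|x_n|\to\infty$, and {\it small\/} if $x_n\to0$.
\end{definition}

\begin{lemma}\label{dichotomy}
There is a finite colouring of $\bec$ such that every injective sequence $X$ with
$X\cup\SP(X)$ monochromatic has a subsequence which is large or small.
\end{lemma}

\begin{proof}
Give $0$ its own colour, and colour $z\neq0$ by
\begin{itemize}
\item[(1)] $\lfloor2\log_2|z|\rfloor$ modulo $4$,
\item[(2)] $\kappa(L(z))$, and
\item[(3)] whether or not $\|L(z)\|\in\{2^{-j}:j\in\ben\}$.
\end{itemize}
Let $X\cup\SP(X)$ be monochromatic. Being infinite, it does not contain $0$. We
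may assume that $x_n\to\alpha\in\bec\cup\{\infty\}$ and $L(x_n)\to\beta\in\bet$.
If $\alpha\in\bec^*$, then $x_n+x_{n+1}\to2\alpha$, and by (1) both
$2\log_2|\alpha|$ and $2\log_2|\alpha|+2$ lie in one set $[j,j+1]+4\bez$, which
is impossible. So $\alpha\in\{0,\infty\}$. Since $L(x_nx_{n+1})\to2\beta$, Lemma
\ref{kappa} gives $\beta=0$.

Suppose that some $L(x_n)$ is $0$. By (2), the modulus of every member of
$X\cup\SP(X)$ is then an integer power of $2$. If $\alpha=0$, it follows that
$|x_n+x_m|=|x_n|$ for $n\in\{1,2\}$ and all large $m$, so two distinct circles
have infinitely many common points. If $\alpha=\infty$, it follows that
$|x_n+x_m|=|x_m|$ for $n\in\{1,2\}$ and all large $m$, so two distinct lines have
infinitely many common points. Hence no $L(x_n)$ is $0$.

Now $L(x_1x_m)$ tends to $L(x_1)\neq0$ and is never equal to it, so
$\|L(x_1x_m)\|$ is not a power of $2$ when $m$ is large. By (3), no $\|L(x_n)\|$
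is a power of $2$.
\end{proof}

Large sequences are the simpler to deal with. We colour by a quadratic function,
in the spirit of the spherical colourings of \cite{EGMRSS}, so that the colours of
the sums carry information about the products.

\begin{lemma}\label{large}
There is a finite colouring of $\bec$ for which no large sequence $X$ has
$\FS(X)\cup\SP(X)$ monochromatic.
\end{lemma}

\begin{proof}
As a vector space over $\beq$, the field $\bec$ is isomorphic to a complement of
$\beq$ in $\ber$. So there is an injective additive homomorphism
$\lambda:\bec\to\bet$. Colour $z$ by
\begin{itemize}
\item[(1)] $\kappa(\lambda(z))$,
\item[(2)] $\arc(\lambda(z^2/2))$, and
\item[(3)] whether or not $\|L(z)\|<\|\lambda(z)\|$.
\end{itemize}
Suppose that $X$ is large and $\FS(X)\cup\SP(X)$ is monochromatic. Let $x=x_1$.
Passing to a subsequence which retains the first term, we may assume that
$\lambda(x_m)\to\beta$ and $\lambda(xx_m)\to\sigma$. Since
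$\lambda(x_m+x_{m+1})\to2\beta$, we have $\beta=0$ by (1).

Fix $M\in\ben$ and let $y_m=x_{m+1}+x_{m+2}+\ldots+x_{m+M}$. Then
$$\lambda\big((x+y_m)^2/2\big)-\lambda(y_m^2/2)=\lambda(x^2/2)+\lambda(xy_m)
\to\lambda(x^2/2)+M\sigma\,.$$
Both $y_m$ and $x+y_m$ are in $\FS(X)$, so (2) gives
$\|\lambda(x^2/2)+M\sigma\|\leq\frac18$. This holds for every $M\in\ben$, and on
subtracting we find that $\|M\sigma\|\leq\frac14$ for every $M\in\ben$. Therefore
$\sigma=0$.

As $m\to\infty$ we have $|x+x_m|/|x_m|\to1$, and so
$$\begin{array}{ll}
L(x+x_m)\to0,&\lambda(x+x_m)\to\lambda(x)\neq0,\\[2pt]
L(xx_m)\to L(x)\neq0,\quad&\lambda(xx_m)\to0.
\end{array}$$
Thus (3) distinguishes $x+x_m$ from $xx_m$ for large $m$, a contradiction.
\end{proof}

It remains to exclude small sequences. If $L(z)\neq0$, let $\iota(z)$ be the
integer $i\geq0$ such that $\frac14<2^i\|L(z)\|\leq\frac12$. This is essentially
the start position of $\|L(z)\|$ in base $2$, and
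\begin{equation}\label{far}
\|2^{\iota(z)}L(z)\|>\textstyle\frac14\,.
\end{equation}
Let $X$ be small. Then $\iota(x_n)\to\infty$. For fixed $n$, both $L(x_n+x_m)$
and $L(x_nx_m)$ tend to $L(x_n)$, and $\|L(x_n)\|$ is neither $0$ nor a power of
$2$. Hence
\begin{equation}\label{shared}
\iota(x_n+x_m)=\iota(x_nx_m)=\iota(x_n)\quad\hbox{for all sufficiently large }m.
\end{equation}

Before giving the details, we describe how this is used in the central case, that
of a small sequence of rationals whose denominators involve larger and larger
primes. Let $x$ be a fixed term, let $y$ be a much later term, and let $p$ be the
largest prime in the denominator of $y$. Then $p$ is also the largest prime in the
denominators of $x+y$ and $xy$. Write $d(z)$ for the leading digit of the $p$-adic
expansion of $z$, meaning the coefficient of the most negative power of $p$. Then
$$d(x+y)=d(y)\quad\hbox{and}\quad d(xy)\equiv x\,d(y)\pmod p\,.$$
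We would like to colour the digits so that $d$ and $xd$ always differ in colour.
With a bounded number of colours this cannot be done for all $x\neq1$ at once.

However, by (\ref{shared}) both $x+y$ and $xy$ reveal the number $i=\iota(x)$, so
the colouring of the digits may depend on $i$. By (\ref{far}), the single
character $2^iL$ is far from $0$ at every $x$ with $\iota(x)=i$. As $p\to\infty$,
this character can be approximated pointwise by multiplicative characters modulo
$p$. We colour a digit by the arc containing the value of the approximating
character, and this separates $x+y$ from $xy$.

Thus three ideas are involved.
\begin{itemize}
\item[(1)] Colouring by start positions and leading digits, and then passing to a
limit, as in \cite{DHLS}.
\item[(2)] Comparing two parameters which respond differently to addition and to
multiplication. This goes back to \cite{H84} and is isolated in \cite{HIL}. We
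used it in Lemma \ref{large}, and we use it again when the primes stay bounded.
\item[(3)] Letting the start position of $\|L(z)\|$ decide how the leading digit
of $z$ is coloured. As far as we know this is new.
\end{itemize}

We turn to the formal argument. In a general countable field, the part of the
leading digit is played by a coset of a finitely generated subring.

\begin{lemma}\label{digit}
Let $K$ be a countable subfield of $\bec$ and let $\chi:K^*\to\bet$ be a
homomorphism. There is a function $\Phi:K\to\bet$ with the following property. If
$x\in K^*$ and $\langle y_m\rangle_{m=1}^\infty$ is an injective sequence in $K$
having only finitely many terms in each finitely generated subring of $K$, then
$$\Phi(xy_m)-\Phi(x+y_m)\to\chi(x)\,.$$
\end{lemma}

\begin{proof}
Enumerate $K^*$ as $a_1,a_2,\ldots$, and let $\Gamma_j$ be the multiplicative
group generated by $a_1,\ldots,a_j$. Let $G_j$ be the compact group of
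homomorphisms $\Gamma_j\to\bet$, and let
$$U_j=\{\psi\in G_j:\|\psi(a_l)-\chi(a_l)\|<1/j\hbox{ for all }l\leq j\}\,,$$
a nonempty open set. For a subgroup $\Delta$ of $\Gamma_j$, let $\Delta^\perp$ be
the closed subgroup of those $\psi\in G_j$ which vanish on $\Delta$.

We claim that there is a finite set $W_j\subseteq\Gamma_j\setminus\{1\}$ such that
$\Delta^\perp$ meets $U_j$ whenever $\Delta\cap W_j=\emptyset$. Take a continuous
function $f$ on $G_j$ which vanishes outside $U_j$ and has mean $1$ with respect
to Haar measure. By the Stone--Weierstrass Theorem there are a finite set
$W_j\subseteq\Gamma_j\setminus\{1\}$ and a function
$$\textstyle P(\psi)=c+\sum_{\gamma\in W_j}c_\gamma\exp\big(2\pi\sqrt{-1}\,\psi(\gamma)\big)$$
with $|P-f|<\frac12$ everywhere. The mean of $\exp(2\pi\sqrt{-1}\,\psi(\gamma))$
over $\Delta^\perp$ is $0$ unless $\gamma\in\Delta$. So if
$\Delta\cap W_j=\emptyset$, then $P$ has mean $c$ over both $G_j$ and
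$\Delta^\perp$. The mean of $f$ over $\Delta^\perp$ therefore differs from $1$ by
less than $1$, and the claim follows.

Let $R_j$ be the subring generated by the elements $a_l$, $a_l^{-1}$ and
$(\gamma-1)^{-1}$, where $l\leq j$ and $\gamma\in W_l$. These rings are finitely
generated, they increase with $j$, and their union is $K$. The group $\Gamma_j$
consists of units of $R_j$, so it acts by multiplication on the additive group
$K/R_j$. If $\gamma\in W_j$ fixes the coset $z+R_j$, then $(\gamma-1)z\in R_j$ and
so $z\in R_j$. Hence the stabiliser of a non-zero coset is disjoint from $W_j$.

In each orbit of non-zero cosets choose a coset $u$, and use the claim to choose
$\psi\in U_j$ vanishing on the stabiliser of $u$. Put
$\Phi_j(\gamma u)=\psi(\gamma)$ for $\gamma\in\Gamma_j$. This is well defined, and
for every non-zero coset $w$ and every $l\leq j$ we have
$$\|\Phi_j(a_lw)-\Phi_j(w)-\chi(a_l)\|<1/j\,.$$
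Define $\Phi(z)=\Phi_j(z+R_j)$ for $z\in R_{j+1}\setminus R_j$, and $\Phi(z)=0$
for $z\in R_1$.

Now let $x=a_l$, and suppose that $y_m\in R_{j+1}\setminus R_j$ with $j\geq l$.
Since $x$ is a unit of $R_j$, both $x+y_m$ and $xy_m$ lie in
$R_{j+1}\setminus R_j$, and $x+y_m+R_j=y_m+R_j$. So
$\|\Phi(xy_m)-\Phi(x+y_m)-\chi(x)\|<1/j$. By hypothesis, $j\to\infty$ as
$m\to\infty$.
\end{proof}

To pass from countable fields to $\bec$ we use a well ordered transcendence basis,
much as a well ordered Hamel basis is used for sums in \cite{HLS}. Fix a
transcendence basis $B$ of $\bec$ over $\beq$. For finite $s\subseteq B$, let
$K_s$ be the algebraic closure of $\beq(s)$ in $\bec$, a countable field. For
$t\in B$, the partial derivative with respect to $t$ on $\beq(B)$ extends uniquely
to a derivation $\partial_t$ of $\bec$, which vanishes on $K_s$ if $t\notin s$.
The {\it support\/} of $z\in\bec$ is the finite set
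$$\supp z=\{t\in B:\partial_tz\neq0\}\,.$$
If $\partial_tz=0$, then applying $\partial_t$ to the minimal equation of $z$ over
$\beq(B)$ shows that its coefficients do not involve $t$. Hence $z\in K_{\supp z}$.

For $x,y\in\bec^*$ we have
$$\partial_t(x+y)=\partial_tx+\partial_ty\quad\hbox{and}\quad
\frac{\partial_t(xy)}{xy}=\frac{\partial_tx}x+\frac{\partial_ty}y\,.$$
These identities give the following two facts.
\begin{itemize}
\item[(S1)] The supports of $x+y$ and $xy$ are contained in $\supp x\cup\supp y$,
and contain every $t$ which lies in exactly one of $\supp x$ and $\supp y$.
\item[(S2)] If a finite set $s$ is contained in the support of every term of $X$,
then after passing to a subsequence it is contained in the support of every member
of $\SP(X)$.
\end{itemize}
For (S2), arrange for each $t\in s$ that the numbers $\partial_tx_n$ have their
arguments in one interval of length $\pi/2$, and likewise the numbers
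$(\partial_tx_n)/x_n$.

The next lemma treats the sequences in $K_s$ to which Lemma \ref{digit} does not
apply. For $\beq$ only the case $s=\emptyset$ is needed.

\begin{lemma}\label{ring}
There is $r\in\ben$ such that for each finite $s\subseteq B$, the field $K_s$ has
a colouring with at most $r$ colours and with the following property. If $X$ is a
small sequence in a finitely generated subring of $K_s$, and every term has
support $s$, then $\SP(X)$ is not monochromatic.
\end{lemma}

\begin{proof}
If $s=\emptyset$, let $F=\beq$, equipped with its usual absolute value and its
$p$-adic absolute values. Otherwise choose $t\in s$, let $k=K_{s\setminus\{t\}}$,
and let $F=k(t)$, equipped with the absolute values $2^{-\ord_a}$ for
$a\in k\cup\{\infty\}$. In both cases $K_s$ is an algebraic closure of $F$. Let
$V$ be the set of all extensions of these absolute values to $K_s$.

We recall the standard facts about the restrictions of the members of $V$ to a
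finite extension $E$ of $F$. A given member of $E^*$ has absolute value $1$ for
all but finitely many of them. The archimedean ones, which occur only when
$s=\emptyset$, come from the finitely many embeddings of $E$ in $\bec$. Each of
the others is discrete, and its non-zero values are rational powers of a prime.
Consequently
$$H(z)=\max_{v\in V}|z|_v$$
exists for every $z\in K_s$ and is an algebraic number. Clearly
$$H(zw)\leq H(z)H(w)\quad\hbox{and}\quad|H(z+w)-H(w)|\leq H(z)\,.$$
Colour $z\in K_s$ by
\begin{itemize}
\item[(1)] the parity of $\lfloor\log_2\ln H(z)\rfloor$,
\item[(2)] $\kappa(\ln H(z)+\bez)$, and
\item[(3)] whether or not $\|\ln H(z)\|<|z|$.
\end{itemize}
The number of colours is bounded independently of $s$.

Let $X$ be as in the statement, lying in the finitely generated ring $R$, and
suppose that $\SP(X)$ is monochromatic. The field $E$ generated by $F$ and $R$ is
a finite extension of $F$. A non-archimedean absolute value which is at most $1$
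on the generators of $R$ is at most $1$ on $R$. So only finitely many of our
absolute values on $E$ exceed $1$ anywhere on $R$.

If $s=\emptyset$, then for each $C$ there is $N\in\ben$ such that $Nz$ is an
algebraic integer whenever $z\in R$ and $H(z)\leq C$. The conjugates of $Nz$ have
modulus at most $NC$, and $E$ contains only finitely many such algebraic integers.
So $H(x_n)\to\infty$ in this case. If $s\neq\emptyset$, then $H(x_n)>1$ for every
$n$. For otherwise all conjugates of $x_n$ over $F$ have absolute value at most
$1$ at every $v\in V$. The coefficients of its minimal polynomial then have no
poles, so they lie in $k$. This gives $x_n\in k$, although $t\in\supp x_n$.

In either case we may assume, by the pigeonhole principle, that there is one
$v\in V$ with $H(x_n)=|x_n|_v>1$ for all $n$. It follows that
$$H(x_nx_m)=H(x_n)H(x_m)\,.$$

Suppose that $H(x_n)$ does not tend to infinity. Then $s\neq\emptyset$, and since
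$v$ is discrete on $E$ there are three terms $x,y,w$ at which $H$ has the same
value $c>1$. Here $H$ satisfies the ultrametric inequality and $H(2x)=c$. As
$2x=(x+y)+(x+w)-(y+w)$, the value of $H$ at one of these three sums is exactly
$c$. But $H(xy)=c^2$, contrary to (1). So $H(x_n)\to\infty$.

We may assume that $\ln H(x_m)+\bez\to\beta\in\bet$. Since
$H(x_1+x_m)/H(x_m)\to1$, we have $\ln H(x_1+x_m)+\bez\to\beta$, while
$\ln H(x_mx_{m+1})+\bez\to2\beta$. By (2), $\beta=0$. Therefore
$$\begin{array}{ll}
\|\ln H(x_1+x_m)\|\to0,&|x_1+x_m|\to|x_1|>0,\\[2pt]
\|\ln H(x_1x_m)\|\to\|\ln H(x_1)\|,\quad&|x_1x_m|\to0.
\end{array}$$
Now $H(x_1)$ is algebraic and greater than $1$, and $e$ is transcendental, so
$\|\ln H(x_1)\|>0$. This contradicts (3).
\end{proof}

\begin{lemma}\label{constant}
There is a finite colouring of $\bec$ such that, if $X$ is a small sequence whose
terms all have the same support, then $\SP(X)$ is not monochromatic.
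\end{lemma}

\begin{proof}
For each finite $s\subseteq B$ and each integer $i\geq0$, let $\Phi_{s,i}$ be the
function given by Lemma \ref{digit} for the field $K_s$ and the homomorphism
$2^iL$. Given $z\in\bec$, let $s=\supp z$, and colour $z$ by
\begin{itemize}
\item[(1)] its colour in the colouring of $K_s$ from Lemma \ref{ring}, regarded as
a member of $\{1,2,\ldots,r\}$, and
\item[(2)] $\arc(\Phi_{s,\iota(z)}(z))$.
\end{itemize}
Let $X$ be small, with all terms of support $s$. By (S1) and (S2) we may assume
that all members of $\SP(X)$ have support $s$. If some finitely generated subring
of $K_s$ contains infinitely many terms, then (1) is not constant on $\SP(X)$.

Otherwise let $x=x_1$ and $i=\iota(x)$. By Lemma \ref{digit} and (\ref{far}),
$$\|\Phi_{s,i}(xx_m)-\Phi_{s,i}(x+x_m)\|>\textstyle\frac14$$
for all large $m$. By (\ref{shared}), $\iota(x+x_m)=\iota(xx_m)=i$ for all large
$m$. So (2) distinguishes $x+x_m$ from $xx_m$.
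\end{proof}

When the supports grow, a partial derivative serves as the leading digit. Now
$\iota(z)$ selects the variable as well as the character.

\begin{lemma}\label{growing}
There is a finite colouring of $\bec$ such that, if $X$ is a small sequence with
$|\supp x_n|\to\infty$, then $\SP(X)$ is not monochromatic.
\end{lemma}

\begin{proof}
Well order $B$, and for purposes of comparison identify its members with ordinals.
For $1\leq i\leq|\supp z|$, let $t_i(z)$ be the $i$th largest member of $\supp z$.
Colour $z$ by
$$\arc\big(2^iL(\partial_tz)\big),\quad\hbox{where }i=\iota(z)\hbox{ and }t=t_i(z).$$

Let $X$ be small with $|\supp x_n|\to\infty$. Every sequence of ordinals has a
constant or a strictly increasing subsequence. By a diagonal argument we may
therefore assume that, for each $j$, the sequence $\langle t_j(x_m)\rangle_m$ is
eventually constant or eventually strictly increasing. Let the ordinal $\delta_j$
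be its limit. Then $\delta_1\geq\delta_2\geq\ldots$, so there exist $k\in\ben$ and
$\delta$ such that $\delta_j=\delta$ for all $j\geq k$.

After discarding finitely many terms, we have for every $m$ that $|\supp x_m|>k$
and $t_{k+1}(x_m)<t_k(x_m)\leq\delta$. We may also assume that for each $j\leq k$
the sequence $\langle t_j(x_m)\rangle_m$ is constant or strictly increasing. Let
$s$ be the set of values of the constant ones among these $k$ sequences. By (S2)
we may assume that $s$ is contained in the support of every member of $\SP(X)$.

Since $\iota(x_n)\to\infty$, we can fix a term $x$ with $i=\iota(x)>2k$. Let
$\theta$ be the largest member of $\supp x$ which is less than $\delta$. Choose a
later term $y$ so far along the sequence that
\begin{itemize}
\item[(a)] $\iota(x+y)=\iota(xy)=i$,
\item[(b)] $t_i(y)$ is defined and greater than $\theta$, and
\item[(c)] for each $j\leq k$, either $t_j(y)\in s$ or $t_j(y)\notin\supp x$.
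\end{itemize}
Here (a) is possible by (\ref{shared}), (b) because $\delta_i=\delta>\theta$, and
(c) because a strictly increasing sequence eventually leaves a finite set.

A common member of $\supp x$ and $\supp y$ which exceeds $\theta$ is at least
$\delta$. It is therefore $t_j(y)$ for some $j\leq k$, and by (c) it lies in $s$.
Together with (S1), this shows that the three sets $\supp(x+y)$, $\supp(xy)$ and
$\supp x\cup\supp y$ have the same members above $\theta$. By (b) there are at
least $i$ such members, and at most $2k<i$ of them are greater than or equal to
$\delta$. Hence $t_i(x+y)=t_i(xy)=t$ for some $t$ with $\theta<t<\delta$.

By the choice of $\theta$ we have $t\notin\supp x$, and so $t\in\supp y$. Thus
$\partial_t(x+y)=\partial_ty\neq0$ and $\partial_t(xy)=x\,\partial_ty$, which gives
$$2^iL(\partial_t(xy))-2^iL(\partial_t(x+y))=2^iL(x)\,.$$
By (a) and (\ref{far}), the colours of $x+y$ and $xy$ are different.
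\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Colour $z$ by its colours in Lemmas \ref{dichotomy}, \ref{large}, \ref{constant}
and \ref{growing}, and by the parity of $\lfloor\sqrt{|\supp z|}\rfloor$. Suppose
that $X$ is injective and $\FS(X)\cup\SP(X)$ is monochromatic. By Lemmas
\ref{dichotomy} and \ref{large} we may assume that $X$ is small. By Lemma
\ref{growing}, $|\supp x_n|$ does not tend to infinity, so we may assume that it
has a constant value $d$.

By the $\Delta$-system lemma, any sequence of sets of size $d$ has a subsequence
in which all pairwise intersections are equal. So we may assume that
$\supp x_n\cap\supp x_m=s$ whenever $n\neq m$. By Lemma \ref{constant} we have
$|s|<d$. Thus the support of each term has a member which is in the support of no
other term.

Let $b_M=|\supp(x_1+x_2+\ldots+x_M)|$. Then $b_M\geq M$ and $b_{M+1}\leq b_M+d$.
For every sufficiently large $j$, the first $b_M$ which is at least $j^2$ is
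therefore less than $(j+1)^2$. So $\lfloor\sqrt{b_M}\rfloor$ takes both parities,
a contradiction.
\end{proof}

\section{Some consequences}

We first record the answer to the questions raised in the introduction.

\begin{corollary}
Let $K$ be $\beq$, or $\ber$, or any other field of characteristic $0$ whose
cardinality is at most that of the continuum. There is a finite colouring of $K$
for which no injective sequence $X$ has $\FS(X)\cup\FP(X)$ monochromatic.
\end{corollary}

\begin{proof}
Such a field embeds in $\bec$, and $\SP(X)\subseteq\FS(X)\cup\FP(X)$.
\end{proof}

In particular, the hypothesis on the colour classes in Theorem \ref{thmbhl} cannot
be omitted.

For sequences of rationals, sums of more than two terms were used only in Lemma
\ref{large}, to show that $\lambda(xx_m)\to0$. The following lemma lets us do
without them.

\begin{lemma}\label{divisible}
There is a finite colouring of $\ber$ such that, if all the numbers $u_n$ and
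$u_n+u_m$ with $n<m$ have the same colour, then along some subsequence
$\|u_n/q\|\to0$ for every $q\in\ben$.
\end{lemma}

\begin{proof}
Let $k(u)=\lfloor u+\frac12\rfloor$. If $k(u)\neq0$, let $j(u)$ be the least
$j\in\ben$ such that $(2j)!$ does not divide $k(u)$. Colour $u$ by
$\kappa(u+\bez)$, by the parity of $j(u)$, and by
$\kappa\big(k(u)/(2j(u))!+\bez\big)$.

Given a sequence as in the statement, let $k_n=k(u_n)$. We may assume that
$u_n+\bez$ converges, and by Lemma \ref{kappa} its limit is $0$. So
$u_n-k_n\to0$, and $k(u_n+u_m)=k_n+k_m$ for large $n<m$. We may also assume that
$k_n$ is eventually constant modulo each positive integer. It suffices to show
that the eventual residue modulo $(2j)!$ is $0$ for every $j$.

If not, take the least $j$ for which this residue $a$ is non-zero, and let $n<m$
be large. Then $j(u_n)=j$. The number $k_n+k_m$ is divisible by $(2j-2)!$. It is
congruent to $2k_n$ modulo $2\cdot(2j)!$, so it is not divisible by $2\cdot(2j)!$,
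and hence not by $(2j+2)!$. Thus $j(u_n+u_m)\in\{j,j+1\}$, and by parity it equals
$j$. But then $a/(2j)!+\bez$ and its double have the same colour under $\kappa$,
contrary to Lemma \ref{kappa}.
\end{proof}

\begin{theorem}\label{pairs}
There is a finite colouring of $\beq$ for which no injective sequence $X$ has
$X\cup\SP(X)$ monochromatic.
\end{theorem}

\begin{proof}
Rationals have empty support, so by Lemmas \ref{dichotomy} and \ref{constant} it
suffices to exclude large sequences. The homomorphism $\lambda(z)=\sqrt2\,z+\bez$
is injective on $\beq$. Colour $z$ by the colour of $\sqrt2\,z$ in Lemma
\ref{divisible}, and by whether or not $\|L(z)\|<\|\lambda(z)\|$.

If $X$ is large and $X\cup\SP(X)$ is monochromatic, we may assume that
$\lambda(x_m/q)\to0$ for every $q\in\ben$. As $x_1$ is rational, both
$\lambda(x_m)$ and $\lambda(x_1x_m)$ tend to $0$. The last paragraph of the proof
of Lemma \ref{large} now gives a contradiction.
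\end{proof}

For bounded sequences the terms themselves are not needed. The next result was
proved in \cite[Section 5]{HIL} under the assumption that only finitely many
primes divide the denominators.

\begin{theorem}
There is a finite colouring of the positive rationals for which no bounded
injective sequence $X$ has $\SP(X)$ monochromatic.
\end{theorem}

\begin{proof}
By \cite[Section 4]{HIL} there is a finite colouring of the positive reals for
which no injective sequence $X$ that is bounded and bounded away from $0$ has
$\SP(X)$ monochromatic. Refine it by $\kappa\circ L$ and by the colouring of Lemma
\ref{constant}. Suppose that $X$ is a bounded injective sequence of positive
rationals with $\SP(X)$ monochromatic. We may assume that $x_n\to0$ and
$L(x_n)\to\beta$.

Let $A$ be the colour class of $\kappa$ which contains $L(\SP(X))$. Then
$A\neq\{0\}$, because the distinct numbers $x_1+x_m$ converge to $x_1>0$ and so
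cannot all be powers of $2$. Since $L(x_n+x_m)\to L(x_n)$ as $m\to\infty$, the
closure of $A$ contains each $L(x_n)$, and hence $\beta$. It also contains
$2\beta=\lim L(x_nx_{n+1})$, so $\beta=0$.

As $0\notin A$, at most one term has $L(x_n)=0$, and we discard it. No rational
$x$ has $\|L(x)\|=2^{-j}$ with $j\in\ben$. So $X$ is small, contrary to Lemma
\ref{constant}.
\end{proof}

We do not know whether $X\cup\SP(X)$ can be replaced by $\SP(X)$ in Theorem
\ref{pairs}, or whether that theorem holds for $\ber$. Our argument also leaves
open what happens in fields of positive characteristic, and in fields larger than
the continuum.

Our last consequence concerns the Stone--\v Cech compactification $\beta\bec_d$ of
$\bec$ with the discrete topology, whose points are the ultrafilters on $\bec$.
For $A\subseteq\bec$, write $-x+A=\{y:x+y\in A\}$ and $x^{-1}A=\{y:xy\in A\}$. The
two operations of $\bec$ extend to $\beta\bec_d$ by the rules that $A\in p+q$ when
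$\{x:-x+A\in q\}\in p$, and $A\in p\cdot q$ when $\{x:x^{-1}A\in q\}\in p$. (See
\cite{HS}.)

\begin{corollary}
No non-principal ultrafilter $p$ on $\bec$ satisfies $p+p=p\cdot p=p$. In
particular there is no such ultrafilter on $\beq$ or on $\ber$.
\end{corollary}

\begin{proof}
We use the standard argument of Galvin and Glazer. Suppose that $p$ is such an
ultrafilter, and let $A_1\in p$ be a colour class of the colouring in Theorem
\ref{main}. Given $A_n\in p$, the set of $x\in A_n$ with $-x+A_n\in p$ and
$x^{-1}A_n\in p$ belongs to $p$. Choose $x_n$ in this set, different from the
earlier terms, and let $A_{n+1}=A_n\cap(-x_n+A_n)\cap x_n^{-1}A_n$. By induction
on the number of terms, every finite sum or product with least index $n$ lies in
$A_n$. So $\FS(X)\cup\FP(X)\subseteq A_1$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} R. Alweiss, {\it Monochromatic sums and products over $\beq$},
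arXiv:2307.08901.

\bibitem{BHL} V. Bergelson, N. Hindman and I. Leader, {\it Additive and
multiplicative Ramsey theory in the reals and the rationals}, J. Combin. Theory
Ser. A {\bf 85} (1999), 41--68.

\bibitem{BS} M. Bowen and M. Sabok, {\it Monochromatic products and sums in the
rationals}, Forum Math. Pi {\bf 12} (2024), e17.

\bibitem{DHLS} D. Davenport, N. Hindman, I. Leader and D. Strauss, {\it Multiply
partition regular matrices}, Discrete Math. {\bf 322} (2014), 61--68.

\bibitem{DLMMR} M. Di Nasso, L. Luperi Baglini, M. Mamino, R. Mennuni and
M. Ragosta, {\it Ramsey's witnesses}, arXiv:2503.09246.

\bibitem{DLMRV} M. Di Nasso, L. Luperi Baglini, R. Mennuni, M. Ragosta and
A. Vegnuti, {\it Monochromatic sums and quotients in $\ben$}, arXiv:2603.03115.

\bibitem{EGMRSS} P. Erd\H os, R. Graham, P. Montgomery, B. Rothschild, J. Spencer
and E. Straus, {\it Euclidean Ramsey theorems I}, J. Combin. Theory Ser. A
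{\bf 14} (1973), 341--363.

\bibitem{H74} N. Hindman, {\it Finite sums from sequences within cells of a
partition of $\ben$}, J. Combin. Theory Ser. A {\bf 17} (1974), 1--11.

\bibitem{H84} N. Hindman, {\it Partitions and pairwise sums and products},
J. Combin. Theory Ser. A {\bf 37} (1984), 46--60.

\bibitem{HIL} N. Hindman, M.-R. Ivan and I. Leader, {\it Some new results on
monochromatic sums and products in the rationals}, New York J. Math. {\bf 29}
(2023), 301--322.

\bibitem{HL} N. Hindman and I. Leader, {\it Image partition regularity of
matrices}, Combin. Probab. Comput. {\bf 2} (1993), 437--463.

\bibitem{HLS} N. Hindman, I. Leader and D. Strauss, {\it Pairwise sums in
colourings of the reals}, Abh. Math. Semin. Univ. Hambg. {\bf 87} (2017),
275--287.

\bibitem{HS} N. Hindman and D. Strauss, {\it Algebra in the Stone--\v Cech
compactification: theory and applications}, second edition, de Gruyter, Berlin,
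2012.

\bibitem{M} J. Moreira, {\it Monochromatic sums and products in $\ben$}, Ann. of
Math. {\bf 185} (2017), 1069--1090.

\bibitem{O} OpenAI, {\it Monochromatic finite sums and products in the positive
integers}, preprint, September 2026, {\tt github.com/openai/math}.

\end{thebibliography}

\end{document}
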